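\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Exceptional characteristics]{The exceptional characteristics for Lusztig's conjecture grow superexponentially}
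\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a constant $c>0$ such that, for large $n$, every odd prime $p\leq n^{cn}$ occurs as torsion in the local intersection cohomology of a Schubert variety for $GL_n$. Lusztig's conjecture on the simple characters of $SL_n$ fails for all these primes, as long as $p>2n$. Hence no bound that is exponential in the Coxeter number suffices for the conjecture. The proof views Bott--Samelson bimodules as sheaves on a moment graph and calculates their local structure at one vertex, for words that are modelled on a merging network.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan--Lusztig polynomials govern many questions in modular representation theory once the characteristic is large, but it is hard to say what ``large'' means. The purpose of this article is to show that for the special linear groups it means more than exponential in the rank.

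Let $k$ be an algebraically closed field. To each element $z$ of the symmetric group $S_n$ one associates an indecomposable Soergel bimodule $B(z)$ over $k$. In characteristic zero its character is the Kazhdan--Lusztig element $C'_z$. We call a prime $p$ {\em exceptional} for $S_n$ if this fails for some $z$ in characteristic $p$. An exceptional prime occurs as torsion in the local intersection cohomology of a Schubert variety. By a theorem of Soergel \cite{Soe00}, an exceptional prime $p>2n$ contradicts Lusztig's conjecture \cite{Lus80} on the simple characters of $SL_n(k)$.

For fixed $n$ the conjecture holds for almost all $p$ (cf.~\cite{AJS}), and an explicit but enormous bound is given in \cite{Fie12}. For a long time a linear bound was expected. In \cite{Wil17a} Williamson showed that the largest exceptional prime grows at least exponentially in $n$. The number theoretic part of his argument is joint work with Kontorovich and McNamara. To our knowledge this is the best lower bound so far, and it has remained open whether some bound of the form $p>K^n$ is sufficient for Lusztig's conjecture.

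We answer this in the negative. Our main result, Theorem \ref{main}, states that for $n>2^{26}$ {\em every} odd prime
$$
p\leq (2^{-26}n)^{n/1056}
$$
is exceptional for $S_n$. In particular, an odd prime $p$ is exceptional already in rank $O(\log p/\log\log p)$. We have not tried to optimize the constants.

The proof has three parts. The first rests on the main idea of Fiebig's article \cite{Fie08}: a Soergel bimodule can be constructed globally, by translation functors, and then be studied locally, as a sheaf on a moment graph. The global construction tells us how a Bott--Samelson object $M$ decomposes if the characteristic is not exceptional. The local description tells us that $B(y)$ occurs in $M$ precisely if a certain submodule $M^{[y]}$ of the stalk $M^y$ contains a minimal generator.

In the second part we introduce {\em cable diagrams}. Each diagram gives a Bott--Samelson object $M$ and a vertex $y$ for which $M^y$ is a ring and $M^{[y]}$ is a principal ideal. The local test then comes down to a single integer, which is calculated by divided differences. For diagrams with only one non-trivial cable this is the main theorem of \cite{Wil17a} (cf.~also \cite{Wil17b,HW}). In that case each multiplication by a linear form requires a new strand, so there are fewer than $n$ multiplications. The new point is that strands can be reused. If one merges the cables along a binary tree, then $n$ strands allow for a number of multiplications of the order $n\log n$.

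In the third part we let many small cables calculate the binary digits of one integer, each cable contributing about $\log n$ digits, up to a constant factor. The digits can be prescribed freely, so no results from number theory are needed.

We do not determine the true rate of growth, and the known upper bounds remain far larger than $n^{cn}$.

\section{Sheaves on the moment graph of the symmetric group}

In this section we collect what we need from \cite{Fie08}. The numbers of statements refer to the arXiv version of that article.

\subsection{The moment graph}
Let $\CW=S_n$, with simple reflections $s_a=(a,a+1)$, length function $l$ and Bruhat order $\leq$. Let $k$ be an algebraically closed field of characteristic $\neq2$. The permutation representation $k^n$ is reflection faithful and contains a regular orbit. Let $S=k[X_1,\dots,X_n]$, with $\deg X_a=2$ and $w(X_a)=X_{w(a)}$. Denote by $\fm$ the ideal generated by the $X_a$ and by $Q$ the quotient field of $S$.

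For a transposition $t=(a,b)$ with $a<b$ set $\alpha_t=X_a-X_b$. For a simple reflection $s$ let $\partial_sf=(f-sf)/\alpha_s$, and write $\partial_a=\partial_{s_a}$. For $y\in\CW$ set
$$
\pi_y=\prod_{ty<y}\alpha_t.
$$
This is the product of all $X_a-X_b$ such that $a<b$ and $b$ precedes $a$ in the sequence $y(1),\dots,y(n)$.

The moment graph $\CG$ has the vertex set $\CW$ and an edge with label $\alpha_t$ between $y$ and $ty$. Let $\CZ\subset\prod_{y\in\CW}S$ be its structure algebra and $\CV$ the exact category of graded $\CZ$-modules that admit a Verma flag. Its objects are the spaces of global sections of certain sheaves on $\CG$. For $M\in\CV$ there is a canonical decomposition $M\otimes_SQ=\bigoplus_{y\in\CW}M_Q^y$, and at each vertex $y$ there are three $S$-modules
$$
M_y\subset M^{[y]}\subset M^y\subset M_Q^y.
$$
The stalk $M^y$ consists of the $y$-components of all elements of $M$. The submodule $M^{[y]}$ consists of the $y$-components of the elements that vanish at all $z>y$. Finally, $M_y=M\cap M_Q^y$.

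\subsection{Projective objects}
Let $\{C'_z\}$ be the Kazhdan--Lusztig basis of the Hecke algebra of $\CW$ over $\DZ[v,v^{-1}]$. Each $M\in\CV$ has a character $h(M)$ in this algebra. It is additive, and a shift of the grading multiplies it by a power of $v$.

\begin{theorem}[{\cite[Theorem 6.1, Proposition 7.1, Lemma 8.5]{Fie08}}]\label{facts}
Up to shift, the indecomposable projective objects in $\CV$ form a family $B(z)$, $z\in\CW$, and each projective object is a finite direct sum of indecomposable ones. Moreover, the following holds.
\begin{enumerate}
\item $B(z)$ is supported on $\{y\mid y\leq z\}$, and $B(z)^z$ is free of rank one.
\item If $M$ is projective, then $M^y$ is graded free and $M_y=\pi_yM^{[y]}$.
\item If $y<z$, then $B(z)^y\to B(z)^y/B(z)^{[y]}$ is a projective cover.
\item If $M$ is projective, then so is its translate $\vartheta_sM$, and $h(\vartheta_sM)=h(M)C'_s$.
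\end{enumerate}
\end{theorem}

The $B(z)$ correspond to Soergel's indecomposable bimodules and to the sheaves of Braden and MacPherson \cite{BM}. If $k$ has characteristic zero, then $h(B(z))=C'_z$ for all $z$ (cf.~\cite{Soe07} and \cite[Remarks 7.3, Proposition 8.4]{Fie08}).

\begin{definition}
An odd prime $p$ is {\em exceptional} for $S_n$ if, for $k=\overline{\mathbb F}_p$, there is $z\in S_n$ with $h(B(z))\neq C'_z$.
\end{definition}

\subsection{A local test for direct summands}
The next lemma plays the role of the intersection forms in \cite{JMW}.

\begin{lemma}\label{test}
Let $M$ be projective and $y\in\CW$. Then a shift of $B(y)$ is a direct summand of $M$ if and only if $M^{[y]}\not\subset\fm M^y$.
\end{lemma}

\begin{proof}
It suffices to consider $M=B(z)$. If $y\not\leq z$, then $M^y=0$. If $y<z$, then $M^{[y]}\subset\fm M^y$ by Theorem \ref{facts}, (3). If $y=z$, then $M^{[y]}=M^y$ is free of rank one.
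\end{proof}

\section{Bott--Samelson objects}

\subsection{The global construction}
Let $\ul r=(r_1,\dots,r_m)$ be a word in the simple reflections, not necessarily reduced. Set
$$
M(\ul r)=S\otimes_{S^{r_1}}S\otimes_{S^{r_2}}\cdots\otimes_{S^{r_m}}S.
$$
This is a graded $S$-algebra via the first factor. By \cite[Theorem 4.3, Proposition 5.8]{Fie08} we can view it as an object of $\CV$ (the tensor factors are written in the opposite order there). Up to a shift it is $\vartheta_{r_m}\cdots\vartheta_{r_1}B(e)$, so it is projective.

\begin{lemma}\label{global}
Suppose that the characteristic of $k$ is zero or not exceptional for $S_n$. Let $M=M(\ul r)$. Then $M^{[y]}\not\subset\fm M^y$ if and only if $C'_y$ has a non-zero coefficient in $C'_{r_1}\cdots C'_{r_m}$.
\end{lemma}

\begin{proof}
Up to a power of $v$ we have $h(M)=C'_{r_1}\cdots C'_{r_m}$. As $h(B(z))=C'_z$ for all $z$, the coefficient of $C'_y$ counts the shifted copies of $B(y)$ in $M$. Now apply Lemma \ref{test}.
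\end{proof}

\subsection{The stalks}\label{stalks}
A {\em subexpression} of $\ul r$ is an element $\eps\in\{0,1\}^m$. We say that it {\em takes} the $j$-th letter if $\eps_j=1$. Set
$$
w_j(\eps)=r_1^{\eps_1}\cdots r_j^{\eps_j},\qquad
e_{\ul r}(\eps)=\prod_{j=1}^m w_j(\eps)(\alpha_{r_j}),
$$
and call $w_m(\eps)$ the {\em product} of $\eps$. Let $E_y(\ul r)$ be the set of subexpressions with product $y$. An element $f=f_0\otimes\cdots\otimes f_m$ of $M=M(\ul r)$ defines the function
\begin{equation}\label{function}
f(\eps)=f_0\cdot\prod_{j=1}^m w_j(\eps)(f_j)
\end{equation}
on subexpressions. Define an $S$-linear map $\tr\colon M\to S$ by
$$
\tr f=f_0\,\partial_{r_1}(f_1\,\partial_{r_2}(\cdots\partial_{r_m}(f_m)\cdots)).
$$
From $\partial_sf=f/\alpha_s+s(f/\alpha_s)$ we get $\tr f=\sum_\eps f(\eps)/e_{\ul r}(\eps)$.

The $S^s$-module $S$ has the basis $1,\alpha_s$, and in this basis the form $\partial_s(fg)$ has the invertible matrix $\left(\begin{smallmatrix}0&2\\2&0\end{smallmatrix}\right)$. By base change and induction on $m$, the $S$-module $M$ is free of rank $2^m$ and the form $\tr(fg)$ on $M$ is perfect. So \eqref{function} is injective and identifies $M\otimes_SQ$ with the space of all $Q$-valued functions on $\{0,1\}^m$.

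The last tensor factor acts on the coordinate $\eps$ through the product of $\eps$. Hence $M_Q^y$ is the space of functions on $E_y(\ul r)$, and $M^y$ is the ring of restrictions of the functions \eqref{function} to this set.

\begin{lemma}\label{dual}
Let $M=M(\ul r)$. A function $f\colon E_y(\ul r)\to Q$ belongs to $M_y$ if and only if
$$
\sum_{\eps\in E_y(\ul r)}\frac{f(\eps)g(\eps)}{e_{\ul r}(\eps)}\in S\quad\text{for all $g\in M^y$.}
$$
This pairing identifies $M_y$ with $\Hom_S(M^y,S)$.
\end{lemma}

\begin{proof}
Extend $f$ by zero. As the form $\tr(fg)$ is perfect, $f$ lies in $M$ if and only if it pairs to an element of $S$ with each $g\in M$. This is the first claim. Each $S$-linear form on $M^y$ extends to a $Q$-linear form on $M^y_Q$, so it is the pairing with a unique function $f$.
\end{proof}

\section{Cable diagrams}

\subsection{Diagrams and their classes}
A {\em diagram} $\CD$ on $n$ strands comes with a partition of $\{1,\dots,n\}$ into intervals, which we call {\em cables}, a total order on the set of cables, and a homogeneous polynomial $\gamma(\CD)\in\DZ[X_1,\dots,X_n]$, its {\em class}.

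\begin{definition}\label{diagram}
Diagrams are constructed by the following rules. The way in which a diagram was constructed is part of its data.
\begin{enumerate}
\item There is a diagram with the single cable $\{1,\dots,n\}$ and class $1$.
\item ({\em Step}) Suppose that $a$ and $a+1$ lie in the same cable of $\CD$. Then there is a diagram with the same cables, the same order and the class $\partial_a\gamma(\CD)$.
\item ({\em Merge}) Let $\CD'$ and $\CD''$ be diagrams on $n'$ and $n''$ strands, called the left and the right diagram. Add $n'$ to the labels of the strands of $\CD''$. Choose $q\geq0$, cables $c_1<\dots<c_q$ of $\CD'$ and cables $d_1<\dots<d_q$ of $\CD''$. Choose a total order on all cables that extends the two given orders and in which each $d_i$ immediately follows $c_i$. This gives a diagram on $n'+n''$ strands with the class
$$
\gamma(\CD')\,\gamma(\CD'')\prod_{i=1}^q(X_{\min d_i}-X_{\max c_i}).
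$$
We call the pairs $(c_i,d_i)$ the {\em contacts} of the merge.
\end{enumerate}
\end{definition}

An order as in (3) exists for every choice of the $c_i$ and $d_i$. One lists the cables preceding $c_1$ in $\CD'$, then those preceding $d_1$ in $\CD''$, then $c_1,d_1$, and continues in the same way.

\subsection{The word of a diagram}\label{word}
Let $\CD$ be a diagram on $n$ strands. Denote by $J$ the set of all $s_a$ such that $a$ and $a+1$ lie in one cable, by $\CW_J$ the subgroup generated by $J$ and by $w_J$ its longest element. Let $x\in\CW$ be the permutation such that $x(1),\dots,x(n)$ lists the cables in their given order, and the elements of each cable increasingly.

We associate to $\CD$ a word with three kinds of letters. In case (1) it is empty. In case (2) we append the {\em step letter} $x^{-1}s_ax$. In case (3) let $x'$ and $x''$ be the permutations of $\CD'$ and $\CD''$, considered as elements of $S_{n'}\times S_{n''}\subset\CW$, and write $x=x'x''\sigma$. We concatenate
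\begin{itemize}
\item the word of $\CD'$ and the (shifted) word of $\CD''$,
\item a reduced word for $\sigma$, whose letters we call {\em crossing letters},
\item the {\em contact letters} $x^{-1}(\max c_i,\min d_i)x$ for $i=1,\dots,q$.
\end{itemize}
Step letters and contact letters are simple reflections, as they exchange two adjacent positions. The product of all crossing letters in the word of $\CD$ is $x$.

\begin{lemma}\label{rigid}
A subexpression of the word of $\CD$ has its product in $\CW_Jx$ if and only if it takes every crossing letter and no contact letter.
\end{lemma}

\begin{proof}
We follow the construction of $\CD$. Case (1) is clear. In case (2) the new letter $r$ satisfies $\CW_Jxr=\CW_Jx$, so the claim is inherited.

Consider a merge. For $w\in\CW$ let $\inv(w)$ be the number of pairs $i<i'$ with $w(i)>n'\geq w(i')$. This number is invariant under left multiplication by $S_{n'}\times S_{n''}$, and it changes by at most one under right multiplication by a simple reflection. The permutation $\sigma$ lists both $1,\dots,n'$ and $n'+1,\dots,n$ in increasing order, so $\inv(x)=\inv(\sigma)=l(\sigma)$. The $q$ new contact letters exchange pairwise disjoint pairs of adjacent positions. In each of these pairs $x$ has a value $\leq n'$ followed by a value $>n'$. Hence $\inv(x\tau)=l(\sigma)+b$ if $\tau$ is a product of $b$ distinct new contact letters.

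Suppose that a subexpression takes $a$ of the new crossing letters and $b$ of the new contact letters. Write its product as $g\sigma'\tau$, where $g\in S_{n'}\times S_{n''}$ comes from the words of $\CD'$ and $\CD''$. If it lies in $\CW_Jx$, then $g\sigma'\in\CW_Jx\tau$, so
$$
l(\sigma)+b=\inv(g\sigma')\leq a\leq l(\sigma).
$$
Hence $b=0$ and $a=l(\sigma)$. Under these two conditions the product lies in $\CW_Jx$ if and only if $g\in\CW_Jx'x''$. The claim now follows from the claims for $\CD'$ and $\CD''$.
\end{proof}

Let $\ul r=(r_1,\dots,r_m)$ consist of a reduced word for $w_J$, followed by the word of $\CD$. Denote by $x_j$ the product of the crossing letters among $r_1,\dots,r_j$. We can read off the following from the construction.
\begin{enumerate}
\item[(a)] If $r_j$ is a step letter or belongs to the initial word for $w_J$, then $t_j=x_jr_jx_j^{-1}$ lies in $J$, and $x_j(\alpha_{r_j})=\alpha_{t_j}$. For a step letter, $\partial_{t_j}$ is the operator used in that step.
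\item[(b)] If $r_j$ is the letter of a contact $(c,d)$, then $x_j(\alpha_{r_j})=-\lambda_j$, where $\lambda_j=X_{\min d}-X_{\max c}$.
\item[(c)] The product of the $x_j(\alpha_{r_j})$ over the crossing letters of one merge is, up to sign, the product of the roots $X_a-X_b$ for the pairs of strands whose order is reversed by this merge. It is $\CW_J$-invariant, as cables cross as a whole. The product over all merges is $\pm\pi_x$, as two cables can only change their order in the merge that brings them together.
\end{enumerate}

\subsection{The local structure at one vertex}
We keep the notation of Section \ref{word}.

\begin{proposition}\label{local}
Suppose that $\gamma(\CD)$ is a non-zero integer $C$. Let $M=M(\ul r)$ and $y=w_Jx$. Then $M^{[y]}\subset\fm M^y$ if and only if $C=0$ in $k$.
\end{proposition}

\begin{proof}
Let $\ul t$ be the word formed by the elements $t_j$ in (a), and set $N=M(\ul t)$. By Lemma \ref{rigid}, each subexpression of $\ul r$ with product in $\CW_Jx$ takes all crossing letters and no contact letter. So these subexpressions correspond bijectively to the subexpressions $\eps$ of $\ul t$. By induction on $j$ we have
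$$
w_j(\eps)=g_j(\eps)\,x_j,
$$
where $g_j(\eps)\in\CW_J$ is the product of those $t_i$, $i\leq j$, that are taken by $\eps$. In particular, $E_y(\ul r)$ is identified with $E=E_{w_J}(\ul t)$.

We first compare $M$ and $N$. The function \eqref{function} becomes $f_0\prod_jg_j(\eps)(x_jf_j)$. Since $g_j(\eps)$ only changes at the letters of $\ul t$, we can collect the factors between two such letters, and we obtain exactly the corresponding functions for $\ul t$. Hence $M^y$ and $N^{w_J}$ are the same graded ring $A$ of functions on $E$. It is graded free over $S$, and its component of degree zero is $k\cdot 1$. It contains the function
$$
\eta(\eps)=\prod_{\text{$r_j$ a contact letter}}g_j(\eps)(\lambda_j).
$$
The element $g_j(\eps)$ is constant along the crossing letters of each merge. So (a), (b) and (c) give
$$
e_{\ul r}(\eps)=\pm\,\pi_x\,\eta(\eps)\,e_{\ul t}(\eps),
$$
with a sign that does not depend on $\eps$. By Lemma \ref{dual} we have $M_y=\pi_x\eta N_{w_J}$.

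The object $N$ is supported on $\CW_J$, so $N^{[w_J]}=A$. Theorem \ref{facts}, (2), yields $N_{w_J}=\pi_{w_J}A$. Since $\pi_y=\pi_{w_J}\pi_x$, we get $M_y=\pi_y\eta A$, and a second application of Theorem \ref{facts}, (2), shows that
$$
M^{[y]}=\eta A.
$$
So we have to decide whether $\eta\in\fm A$.

By Lemma \ref{dual}, applied to $N$, the formula
$$
\varphi(f)=\pi_{w_J}\sum_{\eps\in E}\frac{f(\eps)}{e_{\ul t}(\eps)}
$$
defines a homogeneous $S$-linear map $A\to S$. Moreover, each $S$-linear map $A\to S$ is of the form $f\mapsto\varphi(gf)$ with $g\in A$. We claim that
\begin{equation}\label{value}
\varphi(\eta)=\pm C.
\end{equation}

We calculate in the twisted group ring $Q\rtimes\CW_J$, which acts faithfully on $Q$. Go through the step letters and contact letters of $\CD$ from left to right, and let $\Theta_1,\dots,\Theta_\nu$ be the corresponding operators, i.e.~$\partial_{t_j}$ for a step letter and multiplication by $\lambda_j$ for a contact letter. By Definition \ref{diagram} we have $\Theta_\nu\cdots\Theta_1(1)=C$.

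Let $\partial_J$ be the product of the divided differences along a reduced word for $w_J$. It is well known that $\partial_J=\pi_{w_J}^{-1}\sum_{w\in\CW_J}(-1)^{l(w)}w$. Its image consists of $\CW_J$-invariants, and each $\Theta_i$ is linear over the invariants. Hence $\Theta_\nu\cdots\Theta_1\partial_J=C\partial_J$. The anti-automorphism $fw\mapsto(-1)^{l(w)}w^{-1}f$ of $Q\rtimes\CW_J$ fixes $\partial_J$ and each $\Theta_i$. Therefore
$$
\partial_J\Theta_1\cdots\Theta_\nu=C\partial_J.
$$
Expand the left hand side using $\partial_t=\alpha_t^{-1}+t\alpha_t^{-1}$. The coefficient of $w_J$ is $\sum_{\eps\in E}\eta(\eps)/e_{\ul t}(\eps)$. On the right hand side it is $\pm C/\pi_{w_J}$. This proves \eqref{value}.

If $C\neq0$ in $k$, then $\varphi(\eta)\notin\fm$, so $\eta\notin\fm A$. Now suppose that $C=0$ in $k$. As $\gamma(\CD)$ has degree zero, $\CD$ has as many steps as contacts, so $\varphi$ lowers degrees by $\deg\eta$. Thus $\varphi(g\eta)\in\fm$ for each homogeneous $g\in A$ of positive degree. For $g$ of degree zero the same follows from \eqref{value}. So each linear form on the free module $A$ maps $\eta$ into $\fm$, i.e.~$\eta\in\fm A$.
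\end{proof}

\begin{theorem}\label{criterion}
Suppose that the class of a diagram on at most $n$ strands is a non-zero integer $C$. Then each odd prime that divides $C$ is exceptional for $S_n$.
\end{theorem}

\begin{proof}
By merging with further cables, without contacts, we can assume that there are exactly $n$ strands. Let $\ul r$ and $y$ be as above. Proposition \ref{local} and Lemma \ref{global} for $k=\mathbb C$ show that $C'_y$ occurs in $C'_{r_1}\cdots C'_{r_m}$. If an odd prime $p$ is not exceptional, then the same two results for $k=\overline{\mathbb F}_p$ show that $p$ does not divide $C$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Start with one cable and merge it with single strands, one at a time, from the left or from the right. For such diagrams Theorem \ref{criterion} is the main theorem of \cite{Wil17a}, for odd primes. The calculation of \eqref{value} is an instance of the nil Hecke formula of He and Williamson \cite{HW}.
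\item Take four cables of size two. Merge the first with the second and the third with the fourth, with one contact each, and merge the two results with two contacts. One step in each cable then gives the class $2$. We have excluded this prime, but the example agrees with the $2$-torsion for $S_8$ that was found by Braden (cf.~\cite{WB}).
\end{enumerate}
\end{remarks}

\section{Calculations with small cables}

From now on we calculate classes modulo the ideal generated by the elementary symmetric polynomials of positive degree in the variables of each cable. This ideal is preserved by steps and merges. It contains no non-zero integer, so a class of degree zero is determined by its residue.

\subsection{Wires and links}
For a cable $c$ set $\xi_c=X_{\min c}$. If $c$ is a single strand, then $\xi_c=0$. A cable of size two is called a {\em wire}. Its two variables are $u=\xi_c$ and $-u$, and $u^2=0$. We denote the wire by $u$ as well, and its divided difference by $\partial_u$. So $\partial_u(f+gu)=g$ if $f$ and $g$ do not involve $u$.

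In both cases $-X_{\max c}=\xi_c$. Hence a contact $(c,d)$ in which $c$ has size at most two contributes the factor $\xi_c+\xi_d$.

\begin{lemma}\label{link}
Let $c\neq d$ be cables of a diagram $\CD$.
\begin{enumerate}
\item There is a diagram with one more strand and the class $\xi_c\cdot\gamma(\CD)$.
\item There is a diagram with four more strands and the class $(\xi_c+\xi_d)\cdot\gamma(\CD)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) merge a single strand, as the left diagram, with $\CD$ and put it in contact with $c$.

For (2) we can assume that $c<d$. Merge two new wires $\zeta$ and $\zeta'$ with a contact and in this order. Then merge the result, as the left diagram, with $\CD$, using the contacts $(\zeta,c)$ and $(\zeta',d)$. Finally apply $\partial_\zeta$ and $\partial_{\zeta'}$. The claim follows from
\[
\partial_\zeta\partial_{\zeta'}\big((\zeta+\zeta')(\zeta+\xi_c)(\zeta'+\xi_d)\big)=\xi_c+\xi_d.\qedhere
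\]
\end{proof}

\subsection{Registers}
A {\em register} is a cable of size five. We denote its variables by $Y_1,\dots,Y_5$ and its divided differences by $\partial_1,\dots,\partial_4$. Set $\omega_j=Y_1+\dots+Y_j$, so $\omega_0=\omega_5=0$, and abbreviate
$$
[a_1,a_2,a_3,a_4]=a_1\omega_1+a_2\omega_2+a_3\omega_3+a_4\omega_4.
$$
For $1\leq i\leq4$ consider the operators
$$
P_i=\partial_i\cdots\partial_1\circ Y_1^{i},\qquad P'_i=\partial_i\cdots\partial_1\circ Y_1^{i-1}.
$$
Operators of this shape are used in \cite{Wil17a} to produce products of elementary matrices.

\begin{lemma}\label{operators}
We have $P_i(1)=1$ and $P'_i(1)=0$. If $j>i$, then $P_i(\omega_j)=\omega_j$ and $P'_i(\omega_j)=0$. If $1\leq j\leq i$, then
$$
P_i(\omega_j)=\omega_{j-1}+\omega_{i+1},\qquad P'_i(\omega_j)=1.
$$
\end{lemma}

\begin{proof}
Let $H_r$ be the complete symmetric polynomial of degree $r$, with $H_r=0$ for $r<0$. We have $\partial_i\cdots\partial_1(Y_1^a)=H_{a-i}(Y_1,\dots,Y_{i+1})$. This gives the first claim, and also the second, since multiplication by $\omega_j$ commutes with each $\partial_b$, $b\neq j$.

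Let $j\leq i$. We use $\partial_j(\omega_jg)=\omega_j\partial_jg+s_jg$ for $g=H_{a-j+1}(Y_1,\dots,Y_j)$ and then apply $\partial_{j+1},\dots,\partial_i$. This shows that $\partial_i\cdots\partial_1(Y_1^a\omega_j)$ equals
$$
\omega_jH_{a-i}(Y_1,\dots,Y_{i+1})+H_{a-i+1}(Y_1,\dots,Y_{j-1},Y_{j+1},\dots,Y_{i+1}).
$$
For $a=i$ this is $\omega_j+\omega_{i+1}-Y_j$, and for $a=i-1$ it is $1$.
\end{proof}

\subsection{Reading, doubling and writing}
Let $u,u',\tilde u,\tilde u'$ be four wires. We define
\begin{align*}
\In&=P_1\circ\partial_u\circ(Y_1+u)\circ P_3\circ\partial_{u'}\circ(Y_1+u'),\\
G_0&=P_1P_3P_1P_2,\qquad G_1=G_0P_1P_3,\\
\Out&=\partial_1\circ(Y_1+\tilde u)\circ\partial_4\partial_3\partial_2\partial_1\circ Y_1^3(Y_1+\tilde u').
\end{align*}
Note that $G_0$ involves $7$ and $G_1$ involves $11$ multiplications by $Y_1$.

\begin{lemma}\label{machine}
Let $b,z\in\DZ$ and $\delta\in\{0,1\}$. Then
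\begin{align*}
\In(bu+zu')&=[0,b,0,z],\\
G_\delta[0,b,0,z]&=[0,2b,0,z+(2+\delta)b],\\
\Out[0,b,0,z]&=b\tilde u+(b+z)\tilde u'+[0,b,z,0].
\end{align*}
Each of these operators fixes all linear forms in the variables of the cables that it does not involve.
\end{lemma}

\begin{proof}
The operator $\partial_u\circ(Y_1+u)$ maps $u$ to $Y_1=\omega_1$ and fixes each polynomial that does not involve $u$. The same holds for $u'$. By Lemma \ref{operators}, the operator $\In$ therefore acts as
$$
bu+zu'\mapsto bu+[z,0,0,0]\mapsto bu+[0,0,0,z]\mapsto[b,0,0,z]\mapsto[0,b,0,z].
$$
The four factors of $G_0$ act as
$$
[0,b,0,z]\mapsto[b,0,b,z]\mapsto[0,b,b,z]\mapsto[b,b,0,z+2b]\mapsto[0,2b,0,z+2b],
$$
and $P_1P_3[0,b,0,z]=P_1[b,0,0,z+b]=[0,b,0,z+b]$. Finally, $\Out=(P_1+\tilde uP'_1)(P_4+\tilde u'P'_4)$ acts as
$$
[0,b,0,z]\mapsto[b,0,z,0]+(b+z)\tilde u'\mapsto[0,b,z,0]+b\tilde u+(b+z)\tilde u'.
$$
The last claim holds because the operators fix $1$ and are linear over the variables of the other cables.
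\end{proof}

\section{Large exceptional primes}

\subsection{Merging along a binary tree}
Denote by $\beta(i)$ the number of ones in the binary expansion of $i-1$. The following lemma is the source of the factor $\log n$: it supplies many multiplications and adds no strand.

\begin{lemma}\label{tree}
Let $R=2^d$ and let $\CU_1,\dots,\CU_R$ be diagrams, each of which contains a register and a cable of size one. Let $F_i$ be a product of the operators $\partial_1,\dots,\partial_4,Y_1$ for the register in $\CU_i$, in which $Y_1$ occurs at most $\beta(i)$ times. Then there is a diagram whose cables are those of $\CU_1,\dots,\CU_R$ and whose class is $\prod_iF_i(\gamma(\CU_i))$.
\end{lemma}

\begin{proof}
If $d=0$, then $F_1$ consists of steps only. Let $d>0$. For $i>R/2$ we have $\beta(i)=\beta(i-R/2)+1$. So we can write $F_i=F''_iY_1^{a_i}F'_i$, where $a_i\in\{0,1\}$, the operator $F_i''$ consists of steps, and $Y_1$ occurs at most $\beta(i-R/2)$ times in $F'_i$.

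By induction there are a diagram $\CD'$ for the $\CU_i$ and $F_i$ with $i\leq R/2$ and a diagram $\CD''$ for the $\CU_i$ and $F'_i$ with $i>R/2$. The diagram $\CD'$ contains at least $R/2$ cables of size one. So we can match the registers of $\CD''$ for which $a_i=1$ with such cables in an order preserving way, and merge $\CD'$ and $\CD''$ with these contacts. This multiplies the class by the variable $Y_1$ of each of these registers. Then we perform the steps in the $F''_i$.
\end{proof}

\subsection{The main theorem}

\begin{proposition}\label{integers}
Let $d>20$, $R=2^d$ and $L=\sum_{i=1}^R\lfloor\beta(i)/11\rfloor$. Then $L\geq R(d-20)/22$. There is an integer $C_0>0$ such that each of the numbers $C_0,C_0+1,\dots,C_0+2^L-1$ is the class of a diagram on fewer than $24R$ strands.
\end{proposition}

\begin{proof}
The estimate follows from $\sum_i\beta(i)=Rd/2$ and $\lfloor\beta/11\rfloor\geq(\beta-10)/11$.

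For $i=1,\dots,R$ take a register and two wires $u_i,u'_i$. Let $\In_i$ be the operator $\In$ for these three cables. For $i<R$ let $\Out_i$ be the operator $\Out$ for the $i$-th register and the wires $\tilde u=u_{i+1}$, $\tilde u'=u'_{i+1}$. Choose $\delta_0,\dots,\delta_{L-1}\in\{0,1\}$. Distribute $G_{\delta_0},G_{\delta_1},\dots$ in this order among the registers, such that the $i$-th register receives $\lfloor\beta(i)/11\rfloor$ of them. Let $F_i$ be the composition of the operators of the $i$-th register, with smaller indices acting first. Set
\begin{equation}\label{program}
C=\partial_4^{(R)}\,F_R\In_R\,\Out_{R-1}F_{R-1}\In_{R-1}\cdots\Out_1F_1\In_1(u_1),
\end{equation}
where $\partial_4^{(R)}$ is the operator $\partial_4$ of the last register.

We calculate $C$ by Lemma \ref{machine}. A pair $(b,z)$, initially $(1,0)$, is handed on from each register to the next. The operator $G_{\delta_j}$ finds $b=2^j$, adds $(2+\delta_j)2^j$ to $z$ and doubles $b$. Each $\Out_i$ adds the current value of $b$ to $z$. It also leaves behind a linear form in the variables of the $i$-th register, which is fixed by the subsequent operators until it is annihilated by $\partial_4^{(R)}$. Since $\partial_4[0,b,0,z]=z$, we obtain
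$$
C=C_0+\sum_{j=0}^{L-1}\delta_j2^j,
$$
where $C_0>0$ does not depend on the $\delta_j$.

It remains to show that $C$ is the class of a diagram. Two multiplications commute, and a divided difference commutes with every operator that does not involve its cable. In \eqref{program} no operator to the left of $\partial_{u_i}$ involves $u_i$, and likewise for $u'_i$. So we can move all divided differences of wires to the far left. Let $\In'_i$ be what remains of $\In_i$. After this, operators that belong to different registers commute with each other, and all of them commute with multiplication by $u_1$. Hence
$$
C=\Big(\prod_{i=1}^R\partial_{u_i}\partial_{u'_i}\Big)\circ\partial_4^{(R)}\circ u_1\circ\Big(\prod_{i=1}^{R-1}\Out_i\Big)\Big(\prod_{i=1}^RF_i\In'_i(1)\Big).
$$

We realize this expression from right to left. We have $\In_i'=P_1\circ(Y_1+u_i)\circ P_3\circ(Y_1+u'_i)$. Start with the $i$-th register and merge it successively with $u'_i$, three single strands, $u_i$ and one more single strand. Each of these is the left diagram and is put in contact with the register. With the appropriate steps in between, this gives a diagram $\CU_i$ on $5+4+4=13$ strands with the class $\In'_i(1)$.

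The operator $F_i$ involves at most $\beta(i)$ multiplications by $Y_1$. So Lemma \ref{tree} gives a diagram on $13R$ strands with the class $\prod_iF_i\In'_i(1)$. By Lemma \ref{link} we can apply each $\Out_i$ at the cost of $4+3+4=11$ strands, and multiply by $u_1$ at the cost of one strand. The remaining operators are steps. In total we have used $13R+11(R-1)+1<24R$ strands.
\end{proof}

\begin{theorem}\label{main}
Let $n>2^{26}$. Then every odd prime
$$
p\leq(2^{-26}n)^{n/1056}
$$
is exceptional for $S_n$.
\end{theorem}

\begin{proof}
Choose $R=2^d$ with $24R\leq n<48R$. Then $d>\log_2n-6>20$, and the number $L$ in Proposition \ref{integers} satisfies
$$
L\geq\frac{n}{48}\cdot\frac{\log_2n-26}{22}=\frac{n}{1056}\log_2(2^{-26}n).
$$
So $p\leq2^L$, and $p$ divides one of the positive integers $C_0,\dots,C_0+2^L-1$. The claim follows from Proposition \ref{integers} and Theorem \ref{criterion}.
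\end{proof}

\subsection{The connection to geometry and representation theory}
Lusztig's conjecture \cite{Lus80} for $SL_n$ in characteristic $p$ expresses the character of a simple module in the principal block by affine Kazhdan--Lusztig polynomials. It applies to the highest weights $\lambda$ with $\langle\lambda+\rho,\alpha_0^\vee\rangle\leq p(p-n+2)$, where $\alpha_0$ is the highest root and $\rho$ is half the sum of the positive roots. For $p>2n$ this region contains the weights $(p-1)\rho+w\rho$, $w\in S_n$, which are the ones studied in \cite{Soe00}. We use the following known consequences of being exceptional.

\begin{theorem}[\cite{Soe00}, cf.~\cite{FW} and the introduction of \cite{Wil17a}]\label{known}
Let $p$ be exceptional for $S_n$.
\begin{enumerate}
\item There is $p$-torsion in a stalk or a costalk of the integral intersection cohomology complex of some Schubert variety in the flag variety of $GL_n(\mathbb C)$.
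\item If $p>2n$, then Lusztig's conjecture fails for $SL_n$ in characteristic $p$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $n$ be sufficiently large. Then each odd prime $p\leq n^{n/1100}$ occurs as torsion in a stalk or a costalk of the integral intersection cohomology complex of a Schubert variety for $GL_n(\mathbb C)$. Lusztig's conjecture for $SL_n$ fails for each prime with
$$
2n<p\leq n^{n/1100}.
$$
In particular, there is no constant $K$ such that the conjecture holds for all $n$ and all $p>K^n$.
\end{corollary}

\begin{proof}
For large $n$ we have $n^{n/1100}\leq(2^{-26}n)^{n/1056}$, so the first two claims follow from Theorems \ref{main} and \ref{known}. By Bertrand's postulate there is a prime between $\frac12n^{n/1100}$ and $n^{n/1100}$. For fixed $K$ and large $n$ it exceeds both $2n$ and $K^n$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item A merge of diagrams on $n'$ and $n''$ strands has at most $\min(n',n'')$ contacts. By induction, a diagram on $n$ strands has at most $\frac12n\log_2n$ contacts. So our construction uses a fixed proportion of the largest possible number.
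\item One can picture the strands as curves, any two of which cross at most once, and the contacts as points where two curves touch without ever crossing. The order of magnitude $n\log n$ is familiar for such configurations in combinatorial geometry (cf.~\cite{PS}). It also appears in the large Boolean Bruhat intervals of \cite{ELPSW}.
\end{enumerate}
\end{remarks}

\end{document}
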